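\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bD}{\overline{\Delta}}
\newcommand{\RG}{R\Gamma}
\newcommand{\bcube}{\overline{\square}}
\newcommand{\ulM}{\underline{M}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\mDA}{\mathrm{mDA}^{\mathrm{eff}}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\colim}{\varinjlim}
\DeclareMathOperator{\Spec}{Spec}
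\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{cor}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{reco}[lemm]{Recollection}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Prismatic cohomology with a ramification filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend absolute prismatic and syntomic cohomology to normal crossings modulus pairs of arbitrary characteristic. The new theories are assembled from Hodge cohomology with modulus, and they are cube invariant and blow-up invariant.

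In mixed characteristic we obtain a complete and exhaustive filtration on the $p$-adic \'etale cohomology of the generic fibre, in all degrees and weights, indexed by divisors in the special fibre. Our main theorem is that this filtration is self-dual. This gives Poincar\'e--Tate and Artin--Verdier duality with a fixed modulus for regular arithmetic schemes whose fibre at $p$ has strict normal crossings support.
\end{abstract}

\maketitle

\section{Introduction}

Kahn, Miyazaki, Saito and Yamazaki enlarged Voevodsky's category of motives in order to make room for wild ramification, \cite{KMSY}. Their category is generated by modulus pairs $(X,X^\infty)$. The cohomology of such a pair should be the cohomology of $X^\circ=X\setminus X^\infty$ with ramification bounded by $X^\infty$. Kelly and Miyazaki \cite{KM1} carried this out for the structure sheaf in characteristic zero, using the line bundle
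\[ \ulM\OO=\OO(X^\infty-|X^\infty|). \]
Differential forms, Witt vectors, Hodge--Witt sheaves, Hochschild homology and reciprocity sheaves followed, \cite{KM2}, \cite{Ko}, \cite{Sh}, \cite{SaM}, \cite{KMS}. All of these theories live over a field.

The formula for $\ulM\OO$ comes from class field theory. In characteristic $p$, the Artin--Schreier complex $\OO(\fl{E/p})\to\OO(E)$ produces characters of Swan conductor at most $E$. Its de Rham--Witt versions are dual to complexes of forms with zeros along $E+|X^\infty|$, \cite{JSZ}, \cite{KrM2}. This duality generalises a classical theorem: a character of a local field has Swan conductor at most $j$ if and only if it kills $1+\m^{j+1}$. The classical theorem holds equally well for $p$-adic fields. However, over $\ZZ_p$ there is no Frobenius on $\OO$ with which to write down the complexes.

In this paper we use the Frobenius of the prismatic structure sheaf $\Delta$ instead. Let $X$ be a regular scheme, $D$ a strict normal crossings divisor, and $E$ a divisor supported on $D$. We define a twist $\Delta(E)$ which lifts $\OO(E)$ by means of Teichm\"uller representatives. For $E\geq 0$ and $q\in\ZZ$ we put
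\[ F^q(E)=\RG\Bigl(\sN^q\Delta\{q\}(E/p)\xrightarrow{\ \varphi_q-1\ }\Delta\{q\}(E)\Bigr). \]
For $E\leq 0$ the second term is replaced with $\Delta\{q\}(E/p)$. Write $F^q_n(E)$ for the reduction modulo $p^n$.

The most interesting case is that in which $D$ is the reduced fibre of $X$ at $p$. Let $i:D\to X$ and $j:X[1/p]\to X$ be the inclusions and set
\[ \Psi^q_n=\RG_{\et}(D,i^*Rj_*\ZZ/p^n(q)). \]
This is $\RG_{\et}(X[1/p],\ZZ/p^n(q))$ when $X$ is proper over $\ZZ_p$, or affine and henselian along $p$. The complexes $F^q_n(E)$ form a ramification filtration of $\Psi^q_n$ in the following sense.

\begin{theorem}[{Thm.~\ref{theo:exh}, Cor.~\ref{cor:range}, Thm.~\ref{theo:swan}}] \label{theo:A}
Let $X$ be a regular separated Noetherian scheme whose reduced fibre $D$ at $p$ is a strict normal crossings divisor. Let $q\in\ZZ$ and $n\geq 1$.
\begin{enumerate}
\item We have $\colim_{E\geq 0}F^q_n(E)\simeq\Psi^q_n$ and $R\varprojlim_{E\leq 0}F^q_n(E)=0$.
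\item For $E\geq 0$ the map $H^iF^q_n(E)\to H^i\Psi^q_n$ is bijective for $i\leq q$ and injective for $i=q+1$.
\item For $E\geq 0$ and $q\geq 0$, the subgroup $H^{q+1}F^q_n(E)$ consists of the classes whose Swan conductor along each component of $D$, in the sense of Kato, is at most the multiplicity of $E$.
\end{enumerate}
\end{theorem}

The main result says that poles and zeros are dual to each other. We write $M^\vee=R\mathrm{Hom}_{\ZZ/p^n}(M,\ZZ/p^n)$, and a quotient of complexes means a cone.

\begin{theorem}[{Thm.~\ref{theo:duality}}] \label{theo:main}
Let $X$ be a regular connected scheme of dimension $d$, proper and flat over $\ZZ_p$, whose reduced special fibre $D$ has strict normal crossings. For every effective divisor $E$ supported on $D$, every $q\in\ZZ$ and every $n\geq1$, the cup product and trace of $X[1/p]$ induce an isomorphism of complexes with finite cohomology groups
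\[ F^{d-q}_n(-E-D)\xrightarrow{\ \sim\ }\bigl(\Psi^q_n/F^q_n(E)\bigr)^\vee[-2d]. \]
\end{theorem}

There is no restriction on $p$, on the weight, or on the multiplicities of the special fibre.

For $X$ proper over $\ZZ$ we can use $F^q_n(E)$ as a local condition at $p$. Let $H^i(X,E;\ZZ/p^n(q))$ be the cohomology of the homotopy fibre product of $\RG_{\et}(X[1/p],\ZZ/p^n(q))$ and $F^q_n(E)$ over $\Psi^q_n$.

\begin{corollary} \label{cor:AV}
Let $X$ be a regular connected scheme of dimension $d$, projective and flat over $\ZZ$. Let $p$ be an odd prime at which the reduced fibre $D$ has strict normal crossings. For every effective divisor $E$ supported on $D$ and all $i,q\in\ZZ$ there is a perfect pairing of finite groups
\[ H^i(X,E;\ZZ/p^n(q))\times H^{2d+1-i}(X,-E-D;\ZZ/p^n(d-q))\to\ZZ/p^n. \]
In particular, $H^{2d}(X,-E-D;\ZZ/p^n(d))$ is dual to the group of characters $\pi_1(X[1/p])\to\ZZ/p^n$ with Swan conductor at most $E$.
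\end{corollary}

Finally, the filtration is motivic. For a modulus pair $\sX=(X,X^\infty)$ let $\ulM\Delta\{q\}(\sX)$ and $\ulM\ZZ_p(q)(\sX)$ be the prismatic and syntomic complexes with twist $E=\lceil X^\infty\rceil-|X^\infty|$.

\begin{theorem}[{Thm.~\ref{theo:real}}] \label{theo:B}
On strict normal crossings modulus pairs of any characteristic, $\ulM\Delta\{q\}$ and $\ulM\ZZ_p(q)$ satisfy Nisnevich descent, cube invariance and blow-up invariance. They are therefore representable in the category $\mDA(S)$ of Koizumi, Miyazaki and Saito over every regular separated Noetherian base $S$.
\end{theorem}

The plan is as follows. After some recollections in \S\ref{sec:review}, we define the twists in \S\ref{sec:def} and show that they are built out of Hodge cohomology with modulus. This gives Theorem~\ref{theo:B}, \S\ref{sec:inv}. The graded pieces of the filtration live in characteristic $p$, and on them one of the two terms of $\varphi_q-1$ vanishes: the identity for poles, and the Frobenius for zeros. Modulo $p$, what remains is one piece of the Hodge filtration and one piece of the conjugate filtration of a de Rham complex, \S\ref{sec:gr}. We compare with \'etale cohomology in \S\ref{sec:et} and with Kato's conductor in \S\ref{sec:swan}. In \S\ref{sec:dual} we reduce Theorem~\ref{theo:main} to Serre duality on the components of $D$. Appendix~\ref{app} contains a calculation with the Cartier operator.

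\emph{Related work.} In equal characteristic, duality in the limit over the modulus is due to Jannsen--Saito--Zhao \cite{JSZ} and Zhao \cite{Zh}. Duality for a fixed modulus is due to Ren--R\"ulling \cite{RR} and Krishna--Majumder \cite{KrM2}. Theorem~\ref{theo:main} and Corollary~\ref{cor:AV} are mixed characteristic counterparts of the theorems of \cite{KrM2}, and the characteristic $p$ model for Theorem~\ref{theo:A}(3) is \cite{KrM1}. In mixed characteristic, Sato \cite{SaK} proved duality without modulus for semistable families. Yamamoto \cite{Ya} treats semistable families with a horizontal modulus, as a pro-system in the multiplicities. For $E=0$, Theorem~\ref{theo:A}(2) is a form of the comparison between syntomic cohomology and nearby cycles, cf.\ \cite{Ts}, \cite{CN}, \cite{BM23}.

Several ideas are borrowed. Our construction rests on the description of log prismatic cohomology \cite{KY} by an infinite root stack, \cite{BLMP}, \cite{DY}. That a filtration on a ring induces one on prismatic cohomology, with Frobenius multiplying the index by $p$, appears in \cite{AKN}. The use of rounded $\QQ$-divisors for blow-up invariance is Koizumi's, \cite{Ko}. Describing syntomic complexes modulo $p$ by the Hodge and conjugate filtrations follows \cite{Bh}, which also contains a refinement of Tate duality for $\Spec\ZZ_p$ without modulus.

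\section{Review of the general theory} \label{sec:review}

We fix a prime $p$. Tensor products and exterior powers of complexes are derived, and $M/p^n$ means $M\otimes^L\ZZ/p^n$. Cotangent complexes $L$ are over $\ZZ$ unless another base is shown.

\begin{reco}[Modulus pairs]\
\begin{enumerate}
\item A \emph{log pair} $(X,D)$ is a regular separated Noetherian scheme with a reduced strict normal crossings divisor. A morphism $(X',D')\to(X,D)$ is a morphism $f:X'\to X$ with $f^{-1}(D)\subseteq D'$ as sets.
\item A \emph{modulus pair} will mean a pair $\sX=(X,X^\infty)$ where $X^\infty$ is an effective $\QQ$-divisor and $(X,|X^\infty|)$ is a log pair. Morphisms are morphisms of log pairs with $X'^\infty\geq f^*X^\infty$. We put $\sX\otimes\bcube=(\PP^1_X,\,X^\infty\times\PP^1+X\times\infty)$. An \emph{snc blow-up} is a morphism $\pi:(\mathrm{Bl}_ZX,\pi^*X^\infty)\to\sX$ where $Z\subseteq|X^\infty|$ is regular and has strict normal crossings with $|X^\infty|$.
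\item Let $\mathrm{mSm}_S$ be the category of smooth separated $S$-schemes of finite type with an effective $\QQ$-divisor of relative strict normal crossings support. The category $\mDA(S)$ consists of the $D(\ZZ)$-valued Nisnevich sheaves on $\mathrm{mSm}_S$ which invert the projections $\sX\otimes\bcube\to\sX$ and the snc blow-ups, \cite{KMS}, where it is also written $\mathrm{mSH}_{S^1}(S,\ZZ)$.
\end{enumerate}
\end{reco}

\begin{reco}[Prisms] \label{reco:prism}
We write ``qrsp'' for quasiregular semiperfectoid. A \emph{sheaf} is a $D(\ZZ)$-valued functor $M$ on qrsp rings with quasisyntomic descent. If $Z$ is a scheme whose $p$-completion is quasisyntomic, $\RG(Z,M)$ is the derived limit of the $M(R)$ over all $\Spf R\to Z$. It can be computed with \v{C}ech complexes of qrsp coverings, \cite[\S4]{BMS}.
\begin{enumerate}
\item A qrsp ring $R$ has an initial prism $(\Delta_R,I)$. It is bounded, $I$ is principal, and $\bD_R=\Delta_R/I$ is an $R$-algebra. The Nygaard filtration is $\sN^i=\varphi^{-1}(I^i)$ for $i\geq0$ and $\sN^i=\Delta_R$ for $i\leq0$. The map $\varphi$ identifies $\Delta_R/\sN^1$ with $R\subseteq\bD_R$. There are invertible modules $\Delta\{q\}$ with $I^a\Delta\{q\}/I^{a+1}=\bD\{q+a\}$, and multiplicative $\varphi$-linear maps $\varphi_q:\sN^q\Delta\{q\}\to\Delta\{q\}$ for $q\in\ZZ$. We write $\iota$ for the inclusion $\sN^q\Delta\{q\}\subseteq\Delta\{q\}$. All of these modules are derived $(p,I)$-complete sheaves. See \cite[\S\S7, 12]{BS22} and \cite[\S5]{BL}.
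\item \label{reco:diff} There is a sheaf of complexes of $R$-modules $\Omega^{\mathrm{D}}$, the diffracted Hodge complex. It has an increasing filtration which is exhaustive modulo $p$, with $\gr_j/p=\wedge^jL_R[-j]/p$. There are $R$-linear fibre sequences
\[ \bD\{m\}\to\Omega^{\mathrm{D}}\to\Omega^{\mathrm{D}},\qquad \gr^i_{\sN}\Delta\{q\}\to\Fil_i\Omega^{\mathrm{D}}\to\Fil_{i-1}\Omega^{\mathrm{D}}, \]
\cite[\S4.7, Rem.~5.5.8]{BL}. For qrsp $R$ the complex $\wedge^jL_R[-j]/p$ lies in $D^{\geq-1}$.
\item \label{reco:teich} Let $a=(a_0,a_1,\dots)$ be a compatible system of $p$-power roots in $R$. By completeness, its image in $\bD_R$ lifts uniquely to such a system in $\Delta_R$. We write $[a]$ for the first term of the lift. Then $[-]$ is multiplicative and $\varphi[a]=[a]^p$, \cite[Lem.~2.32]{BS22}. The image of $[a]$ in $\bD_R$ is $a_0$, and its image in $\Delta_R/\sN^1=R$ is $a_0^p$.
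\end{enumerate}
\end{reco}

\begin{reco}[Characteristic $p$, {\cite[\S8, especially Thm.~8.14]{BMS}}] \label{reco:crys}
If $R$ is a qrsp $\FF_p$-algebra then $\Delta_R=A_{\mathrm{crys}}(R)$ is $p$-torsion free, $I=(p)$, the twists $\{q\}$ are trivial and $\varphi_q=\varphi/p^q$. The ring $A=\Delta_R/p$ is the derived de Rham complex of $R$. We write $J^a$ for its Hodge filtration and $C_a$ for its conjugate filtration, with $J^a=A$ for $a\leq 0$ and $C_a=0$ for $a<0$. Both graded rings are $\bigoplus_a\wedge^aL_{R/\FF_p}[-a]$, as algebras over $A/J^1=R$ and over $C_0=R$ respectively. The image of $\sN^a$ in $A$ is $J^a$, and $\varphi_a$ induces an isomorphism $\gr^a_{\sN}\cong C_a$. The resulting map $\gr_J^a\to\gr^C_a$ is the inverse Cartier isomorphism.

On an ind-smooth $\FF_p$-algebra, the cohomology of $A$, $J^a$ and $C_a$ is $\Omega^\bullet$, $\Omega^{\geq a}$ and $\tau^{\leq a}\Omega^\bullet$. Regular $\FF_p$-algebras are ind-smooth by Popescu's theorem.
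\end{reco}

\begin{reco}[\'Etale cohomology] \label{reco:et}\
\begin{enumerate}
\item For qrsp $R$ there is a natural isomorphism, compatible with products,
\[ \bigl[\Delta_R\{q\}[1/I]/p^n\xrightarrow{\varphi_q-1}\Delta_R\{q\}[1/I]/p^n\bigr]\simeq\RG_{\et}(R[1/p],\ZZ/p^n(q)), \]
\cite[Thm.~9.1]{BS22}, \cite[Cor.~3.7, Ex.~4.9]{BS23}.
\item A unit $u$ has a functorial Kummer class in $H^1$ of the weight one syntomic complex. It maps to the \'etale Kummer class under (1). In characteristic $p$ it maps to $\pm\dlog u$ in $H^1(\gr^1_J)$. See \cite[\S\S7.5, 7.6, 8.3]{BL}.
\item The functor $\Psi(Z)=\RG_{\et}(Z_{\FF_p},i^*Rj_*\ZZ/p^n(q))$ sends $\Spec B$ to the cohomology of $B^\wedge_p[1/p]$. It has descent for $p$-completely faithfully flat maps, \cite[\S6, Cor.~6.17]{BM21}.
\end{enumerate}
\end{reco}

\section{The complexes $F^q(E)$} \label{sec:def}

Let $(X,D)$ be a log pair, $D_1,\dots,D_r$ the components of $D$, and $\Gamma=\bigoplus_i\ZZ[1/p]\,D_i$. We call $E\in\Gamma$ \emph{integral} if its multiplicities are integers.

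\begin{defi}
Consider the $\Gamma$-graded $\OO_X$-algebra
\[ \sB=\bigoplus_{E\in\Gamma}\sB_E,\qquad \sB_E=\OO_X(\fl E)\cdot s^E. \]
Put $T=\Spec_X\sB$. The diagonalisable group $G=\Spec\ZZ[\Gamma]$ acts on $T$. For a component $Y$ of $D$, let $T_Y=\Spec_X\sB_Y$ be the closed subscheme where $s^{\epsilon Y}=0$ for all $\epsilon>0$.
\end{defi}

Thus $\sB_{Y,E}=\OO_X(\fl E)|_Y$ if the multiplicity of $E$ along $Y$ is an integer, and $\sB_{Y,E}=0$ otherwise. If $x_i$ is a local equation for $D_i$, then with $s_i=s^{D_i}$ and $u_i=x_is^{-D_i}$ we have
\begin{equation} \label{equa:local}
\sB=\OO_X[u_i^{\pm1},s_i^{1/p^\infty}]/(u_is_i-x_i)_{1\leq i\leq r}.
\end{equation}
The subring in which only $p^m$th roots are adjoined is regular. Indeed, where $x_i$ is a unit we can eliminate $u_i$, and dividing by the remaining $s_i^{1/p^m}$ leaves a Laurent polynomial ring over a stratum of $D$. So $\sB$, and likewise $\sB_Y$, is locally a filtered colimit of regular rings along flat maps. In particular $T\times G^m$ and $T_Y\times G^m$ have quasisyntomic $p$-completions.

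\begin{defi}
Let $\sC$ be the following category.\footnote{As usual, we bound the cardinality of the rings.} An object is a pair $(R,t)$ with $R$ qrsp and $t:\Spf R\to T$. A morphism $(R,t)\to(R',t')$ is a pair $(\alpha:R\to R',\ g\in G(R'))$ with $t'=g\cdot\alpha(t)$. Let $\sC_Y$ be the full subcategory where $t$ factors through $T_Y$.

Let $E\in\Gamma$. If $M$ is a sheaf of $R$-modules, $M\otimes\OO(E)$ is the functor $(R,t)\mapsto M(R)$ on which $(\alpha,g)$ acts by $g(E)M(\alpha)$. If $M$ is a sheaf of $\Delta$-modules, $M(E)$ is defined in the same way with $g(E)$ replaced by its Teichm\"uller lift $[(g(E/p^m))_m]$.
\end{defi}

For $W\geq0$ the elements $\sigma^W=[(t(s^{W/p^m}))_m]$ form a global section of $\Delta(W)$. Multiplication by $\sigma^W$ gives transition maps $M(E)\to M(E+W)$. By Recollection~\ref{reco:prism}\eqref{reco:teich}, $\varphi_q$ maps $\sN^q\Delta\{q\}(E/p)$ to $\Delta\{q\}(E)$, and
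\begin{equation} \label{equa:twists}
\bD\{m\}(E)=\bD\{m\}\otimes\OO(E),\qquad (\gr^i_{\sN}\Delta\{q\})(E/p)=\gr^i_{\sN}\Delta\{q\}\otimes\OO(E).
\end{equation}

We write $\RG(\sC,-)$ for the derived limit over $\sC$. The action groupoid of $G$ on $T$ is the colimit of its nerve, so
\begin{equation} \label{equa:tot}
\RG(\sC,M)=\Tot\RG(T\times G^\bullet,M),
\end{equation}
and similarly for $\sC_Y$. The right side is computed by totalisations and finite limits. Hence $\RG(\sC,-)$ commutes with filtered colimits of (twists of) sheaves which are uniformly bounded below.

\begin{defi} \label{defi:F}
For $E\in\Gamma$ let $\tilde E=\max(E,E/p)$, taken componentwise. Define
\[ \sF^q(E)=\bigl[\sN^q\Delta\{q\}(E/p)\xrightarrow{\ \sigma^{\tilde E-E}\varphi_q-\sigma^{\tilde E-E/p}\iota\ }\Delta\{q\}(\tilde E)\bigr] \]
in degrees $0$ and $1$, and put
\[ F^q(E)=\RG(\sC,\sF^q(E)),\qquad F^q_n(E)=F^q(E)/p^n,\qquad \gr^q_Y(E)=\RG(\sC_Y,\sF^q(E)). \]
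\end{defi}

These complexes are covariant in $E$. A morphism $f$ of log pairs induces a map $s^E\mapsto s^{f^*E}$ of graded algebras, because $f^*\fl E\leq\fl{f^*E}$. It therefore induces a functor $\sC'\to\sC$, along which $M(E)$ restricts to $M(f^*E)$. So we have strictly functorial pullbacks $F^q(E)\to F^q(f^*E)$ when $E\geq0$ or $E\leq0$.

For $E\geq 0\geq E'$ we define a product by the usual formula,
\begin{equation} \label{equa:prod}
\begin{gathered}
\sF^q(E)\otimes\sF^{q'}(E')\to\sF^{q+q'}(E+E'),\\
(x,y)\otimes(x',y')\mapsto(xx',\ y\,\varphi_{q'}(x')+\iota(x)\,y').
\end{gathered}
\end{equation}
The two summands in degree one have twists $E+E'$ and $(E+E')/p$, and are sent to the target by the transition maps. This is a map of complexes, natural in $E$ and $E'$.

Now we relate these objects to Hodge cohomology. Let $\sB^{\ZZ}\subseteq\sB$ be the sum of the pieces of integral degree, and let $\sL$ be the degree zero part of $L_{\sB^\ZZ/\ZZ[s_1,\dots,s_r]}$. Locally $\sB^\ZZ=\OO_X[u_i^{\pm1}]$, so this cotangent complex is $\sL\otimes\sB^\ZZ$. Transitivity for $\ZZ[s]\to\OO_X[s]\to\sB^\ZZ$ gives a triangle
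\begin{equation} \label{equa:res}
L_X\to\sL\to\textstyle\bigoplus_i\OO_{D_i}.
\end{equation}
Thus $\sL$ is the logarithmic cotangent complex. It is $\Omega^1_X(\log D)$ if $X$ and the strata of $D$ are smooth over $\ZZ$.

\begin{lemm} \label{lemm:hodge}
There are natural isomorphisms
\begin{align*}
\RG(\sC,\wedge^jL\otimes\OO(E))/p&\simeq\RG(X,\wedge^j\sL\otimes\sB_E)/p,\\
\RG(\sC_Y,\wedge^jL\otimes\OO(E))/p&\simeq\RG(X,\wedge^j\sL\otimes\sB_{Y,E})/p.
\end{align*}
\end{lemm}

\begin{proof}
The rings $\ZZ[\Gamma]$ and $\ZZ[s_i^{1/p^\infty}]$ are flat over $\ZZ$ and perfect modulo $p$, so their cotangent complexes vanish modulo $p$. Since $\sB=\sB^\ZZ\otimes_{\ZZ[s]}\ZZ[s^{1/p^\infty}]$, we get
\[ L_{T\times G^m}/p=\sL\otimes\sB[\Gamma^m]/p. \]
The same holds for $\sB_Y$. Indeed, if $Y=D_1$ then $s_1$ is a nonzero divisor, so $\sB_Y$ is the derived base change of $\sB$ along $\ZZ[s_1^{1/p^\infty}]\to\ZZ$.

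By flat descent for $\wedge^jL$, \cite[Thm.~3.1]{BMS}, the right side of Eq.\eqref{equa:tot} is now the standard complex computing the cohomology of $G$ with coefficients in the graded complex $\RG(X,\wedge^j\sL\otimes\sB)/p$, twisted by a character. As $G$ is diagonalisable, the result is the summand of degree $E$.
\end{proof}

For $j=0$ and $E=X^\infty-|X^\infty|$ the first complex is the cohomology of $\ulM\OO$ modulo $p$.

By a \emph{diagram of twists} we mean a single arrow, a commutative square, or two composable arrows with composite zero, of the following kind. The vertices are symbols $(\sC_\alpha,E_\alpha)$ where $\sC_\alpha$ is the category $\sC$ or $\sC_Y$ of some log pair. The arrows are composites of pullbacks, restrictions to $\sC_Y$, and transition maps. We say that a system of coefficients is \emph{exact} on the diagram if its cohomology gives an isomorphism, a Cartesian square, or a fibre sequence respectively. The diagram is \emph{Hodge exact} if $\wedge^jL\otimes\OO(E_\alpha)/p$ is exact for all $j$.

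\begin{lemm}[D\'evissage] \label{lemm:dev}
If a diagram of twists is Hodge exact, then $\Delta\{q\}(E_\alpha)$ is exact. If the diagram with twists $E_\alpha/p$ is also Hodge exact, then $\sN^q\Delta\{q\}(E_\alpha/p)$ is exact.
\end{lemm}

\begin{proof}
By induction $\Fil_i\Omega^{\mathrm D}\otimes\OO(E_\alpha)/p$ is exact for every $i$. These sheaves lie in $D^{\geq-1}$, so their colimit is exact too. By Recollection~\ref{reco:prism}\eqref{reco:diff} and Eq.\eqref{equa:twists}, the sheaves $\bD\{m\}(E_\alpha)$ and $(\gr^i_\sN\Delta\{q\})(E_\alpha/p)$ are exact modulo $p$. They are derived $p$-complete, so they are exact. The first claim follows by $I$-completeness. The second follows from the first, applied to $E_\alpha/p$, because $\Delta\{q\}/\sN^q$ is a finite extension of the $\gr^i_\sN$.
\end{proof}

\begin{prop} \label{prop:step}\
\begin{enumerate}
\item The cohomology of $\Delta\{q\}(E)$ and of $\sF^q(E)$ does not change if $E$ is replaced with $\fl E$.
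\item For integral $E$ and any component $Y$ of $D$ there is a fibre sequence
\[ F^q(E-Y)\to F^q(E)\to\gr^q_Y(E). \]
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemmas~\ref{lemm:hodge} and~\ref{lemm:dev}. For (1), use $\fl{E/p}=\fl{\fl E/p}$. In (2) the composite is zero because $\sigma^{\epsilon Y}=0$ on $\sC_Y$. The sequence
\[ 0\to\sB_{W-\epsilon Y}\to\sB_W\to\sB_{Y,W}\to0 \]
is exact when $\epsilon\in\{1,1/p\}$ and the multiplicity of $W$ along $Y$ lies in $\epsilon\ZZ$. This covers the three twists $E$, $E/p$ and $\tilde E$.
\end{proof}

\section{Blow-up invariance and cube invariance} \label{sec:inv}

\begin{prop} \label{prop:bu}
Let $(X,D)$ be a log pair, and let $Z\subseteq D$ be regular and have strict normal crossings with $D$. Let $\pi:X'\to X$ be the blow-up in $Z$, with boundary $\pi^{-1}(D)_{\mathrm{red}}$. Then for all $E\in\Gamma$ and all $j$,
\[ \wedge^j\sL(\fl E)\xrightarrow{\ \sim\ }R\pi_*\bigl(\wedge^j\sL'(\fl{\pi^*E})\bigr). \]
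\end{prop}

\begin{proof}
The question is local near a point of $Z$. Choose regular parameters $x_1,\dots,x_m$ with $D=\{x_1\cdots x_r=0\}$ and $Z=\{x_i=0,\ i\in B\}$. Since $Z\subseteq D$, the set $B$ meets $\{1,\dots,r\}$. The parameters define a map $X\to\AA^m_\ZZ$. As they form a regular sequence, $X'$ is the derived pullback of the corresponding blow-up of $\AA^m_\ZZ$.

By transitivity, $\sL$ is an extension of $L_{X/\AA^m}$ by the pullback of the logarithmic forms on $\AA^m_\ZZ$. Compatibly, $\sL'$ is an extension of $\pi^*L_{X/\AA^m}$ by the pullback of the logarithmic forms on the blow-up. Filter the exterior powers accordingly. Base change and the projection formula then reduce us to $X=\AA^m_\ZZ$.

We now use induction on the number of $b\in B$ with $b>r$. If there are none, then $\sL'=\pi^*\sL$. Moreover $\fl{\pi^*E}-\pi^*\fl E$ is $c$ times the exceptional divisor, with $0\leq c<|B|$. The derived direct image of the associated line bundle is $\OO_X$, cf.\ \cite[Prop.~C.2]{KM1}, and the projection formula concludes.

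Otherwise choose such a $b$ and put $H=\{x_b=0\}$. Twist the residue sequence
\[ 0\to\Omega^j_X(\log D)\to\Omega^j_X(\log(D+H))\to\Omega^{j-1}_H(\log D|_H)\to0 \]
by $\fl E$. Compare it with the residue sequence on $X'$ for the strict transform of $H$, which is $\mathrm{Bl}_ZH$. Rounding commutes with restriction to $H$ and to its strict transform, by transversality. The induction hypothesis applies to $(X,D+H)$ and to $(H,D|_H)$, and the claim follows.
\end{proof}

\begin{defi}
For a modulus pair $\sX$ put
\[ \ulM\Delta\{q\}(\sX)=\colim_E\RG(\sC,\Delta\{q\}(E)),\qquad \ulM\ZZ_p(q)(\sX)=\colim_EF^q(E). \]
Here $E$ runs over the elements of $\Gamma$ with $0\leq E\leq(1-\epsilon)X^\infty$ for some $\epsilon>0$.
\end{defi}

These are presheaves of complexes on modulus pairs. By Proposition~\ref{prop:step}(1) the colimits are attained at any index $E$ with $\fl E=\lceil X^\infty\rceil-|X^\infty|$.

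\begin{theo} \label{theo:real}
The presheaves $\ulM\Delta\{q\}$ and $\ulM\ZZ_p(q)$ satisfy Nisnevich descent, and invert snc blow-ups and the projections $\sX\otimes\bcube\to\sX$. Consequently, for every modulus pair $(S,S^\infty)$, evaluating them on $(X,X^\infty+S^\infty|_X)$ for $(X,X^\infty)\in\mathrm{mSm}_S$ defines objects of $\mDA(S)$.
\end{theo}

\begin{proof}
By Lemmas~\ref{lemm:hodge} and~\ref{lemm:dev} it is enough to prove each property for $\RG(X,\wedge^j\sL(\fl W))$, with $W=E$ and $W=E/p$.

The formation of $\sL(\fl W)$ commutes with \'etale pullback by Eq.\eqref{equa:res}. This gives descent. For a blow-up, choose $E$ so close to $X^\infty$ that both $E$ and $\pi^*E$ compute their colimits, and apply Proposition~\ref{prop:bu}. On $\sX\otimes\bcube$ the colimit is attained at a divisor pulled back from $X$. The logarithmic cotangent complex there is the sum of the pullback of $\sL$ and of $\Omega^1_{\PP^1}(\log\infty)=\OO(-1)$, and $\OO(-1)$ has no cohomology on $\PP^1_\ZZ$.
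\end{proof}

\section{The graded pieces} \label{sec:gr}

In this section $Y$ is a component of $D$ on which $p=0$. All rings in $\sC_Y$ are then $\FF_p$-algebras, and we use the notation of Recollection~\ref{reco:crys}. Put $N^q=\sN^q\Delta/p$.

\begin{lemm} \label{lemm:N}
For every $q\in\ZZ$ the maps $\iota,\varphi_q:N^q\to A$ have images $J^q$ and $C_q$. They restrict to isomorphisms
\[ \iota:\ker\varphi_q\xrightarrow{\sim}J^{q+1},\qquad\varphi_q:\ker\iota\xrightarrow{\sim}C_{q-1}. \]
In particular $\ker\iota\cap\ker\varphi_q=0$.
\end{lemm}

\begin{proof}
The images were recalled above. Since $\Delta$ is $p$-torsion free, $\sN^a\cap p\Delta=p\sN^{a-1}$ for all $a$. So $\ker\varphi_q=\sN^{q+1}/p\sN^q$ is the image of $\sN^{q+1}$ in $A$. Similarly $\ker\iota=p\sN^{q-1}/p\sN^q\cong\gr^{q-1}_\sN$, and $\varphi_q(px)=\varphi_{q-1}(x)$.
\end{proof}

The scheme $T_Y$ is locally ind-smooth over $\FF_p$. As in Lemma~\ref{lemm:hodge}, its module of differentials is $\omega\otimes\sB_Y$, where $\omega$ is the degree zero part. So $\omega$ is a flat $\OO_Y$-module. We write
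\[ \omega^a(W)=\wedge^a\omega\otimes_{\OO_Y}\sB_{Y,W}. \]
Suppose that $Y$ is smooth of dimension $d-1$ over $\FF_p$. Then Eq.\eqref{equa:local} shows that $\omega$ is an extension of $\OO_Y$ by $\Omega^1_Y(\log(D-Y)|_Y)$. So $\omega$ is locally free of rank $d$, and
\begin{equation} \label{equa:can}
\omega^d(Y-D)=\Omega_Y^{d-1}.
\end{equation}

\begin{lemm} \label{lemm:dR}
For $W\in\Gamma$ there are isomorphisms, compatible with products,
\[ \RG(\sC_Y,\gr^a_J(W/p))\simeq\RG(Y,\omega^a(W))[-a]\simeq\RG(\sC_Y,\gr^C_a(W)). \]
The cohomology of $J^a(W)$ and of $(A/C_{a-1})(W)$ on $\sC_Y$ lies in degrees $\geq a$, and vanishes if $a>0$ and $\wedge^a\omega=0$.
\end{lemm}

\begin{proof}
By Recollection~\ref{reco:prism}\eqref{reco:teich}, both graded sheaves are $\wedge^aL_{-/\FF_p}[-a]\otimes\OO(W)$. So the isomorphisms follow as in Lemma~\ref{lemm:hodge}. For the rest use Eq.\eqref{equa:tot}. On $T_Y\times G^m$ the two sheaves compute the hypercohomology of $\Omega^{\geq a}$ and of $\tau^{\geq a}\Omega^\bullet$, and $\Omega^1$ is the pullback of $\omega$.
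\end{proof}

\begin{prop} \label{prop:gr}
Let $E$ be integral, with multiplicity $j$ along $Y$.
\begin{enumerate}
\item (Poles.) If $E\geq0$ and $j>0$, the restriction of $\sF^q(E)/p$ to $\sC_Y$ is
\[ \sP=[N^q(E/p)\xrightarrow{\varphi_q}A(E)]. \]
Its kernel is $\sP_0\cong J^{q+1}(E/p)$ and its cokernel is $(A/C_q)(E)$. The complex $\gr^q_Y(E)/p$ lies in $D^{\geq q+1}$, and
\[ H^{q+1}(\gr^q_Y(E)/p)=H^{q+1}(\sC_Y,\sP_0)\hookrightarrow H^0(Y,\omega^{q+1}(E)). \]
\item (Zeros.) If $E\leq0$ and $j<0$, the restriction is
\[ \sZ=[N^q(E/p)\xrightarrow{-\iota}A(E/p)]. \]
Its kernel is $\sZ_0\cong C_{q-1}(E)$ and its cokernel is $(A/J^q)(E/p)$. The complex $\gr^q_Y(E)/p$ lies in $D^{\leq q+\dim Y}$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1) the divisor $\tilde E-E/p$ has positive multiplicity along $Y$, so the second term of the differential in Definition~\ref{defi:F} vanishes on $\sC_Y$. In (2) the same is true of $\tilde E-E$ and the first term. The kernels and cokernels are given by Lemma~\ref{lemm:N}. The statements on cohomology follow from Lemma~\ref{lemm:dR}; the injection is induced by $J^{q+1}\to\gr_J^{q+1}$.
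\end{proof}

\section{Comparison with \'etale cohomology} \label{sec:et}

We call a log pair \emph{vertical} if $D$ is the reduced fibre of $X$ at $p$.

\begin{theo} \label{theo:exh}
For a vertical log pair there is a natural isomorphism $\colim_EF^q_n(E)\simeq\Psi^q_n$, under which Eq.\eqref{equa:prod} becomes the cup product. Moreover $R\varprojlim_{E\leq0}F^q_n(E)=0$.
\end{theo}

\begin{proof}
Let $P=\mathrm{div}(p)$, fix $(R,t)\in\sC$, and put $\sigma=\sigma^P\in\Delta_R$. The element $ps^{-P}$ is a unit of $\sB$, so the image of $\sigma$ in $\bD_R$ is $p$ times a unit. Choose a unit $v\in\Delta_R$ with $\sigma-pv\in I$. Since $\varphi(\sigma)=\sigma^p$, we have $\delta(\sigma-pv)\equiv-\varphi(v)$ modulo $p$. So $\sigma-pv$ is distinguished, and it generates $I$ by \cite[Lem.~2.24]{BS22}. Hence
\[ (p,I)=(p,\sigma). \]

The tower $\sF^q(-mP)(R,t)$, $m\geq0$, has constant terms, and its transition maps are multiplication by $\sigma^{P/p}$. Its derived limit vanishes by derived $(p,I)$-completeness. This proves the last claim.

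By Eq.\eqref{equa:twists}, $\sigma^{P/p}$ acts on $\gr^i_\sN$ as $p$ times a unit. So inverting $\sigma$ kills $(\Delta\{q\}/\sN^q)/p^n$. Both terms of $\colim_E\sF^q(E)/p^n$ are therefore $\Delta\{q\}[1/I]/p^n$, and the differential is $\varphi_q-1$. By Recollection~\ref{reco:et}(1) this complex is $(R,t)\mapsto\Psi(\Spec R)$, and Eq.\eqref{equa:prod} is the standard formula for its cup product. By Eq.\eqref{equa:tot} and Recollection~\ref{reco:et}(3),
\[ \colim_EF^q_n(E)=\Tot\Psi(T\times G^\bullet). \]

Consider the map from $T\times G^m$ to the $(m+1)$-fold fibre product of $T$ over $X$. It is integral, because $\Spec_X\sB^\ZZ$ is a $\mathbb G_m^r$-torsor and $\sB[\Gamma^m]$ is integral over its part of integral degrees. It is an isomorphism over $X[1/p]$, where $\sB=\OO[\Gamma]$. Direct image along an integral morphism is exact and commutes with base change, so this map induces an isomorphism on $\Psi$. Finally $T\to X$ is faithfully flat, so the totalisation is $\Psi(X)=\Psi^q_n$.
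\end{proof}

\begin{cor} \label{cor:range}
For a vertical log pair:
\begin{enumerate}
\item $\Psi^q_n/F^q_n(E)$ lies in $D^{\geq q+1}$ for every $E\geq0$;
\item $F^q_n(-D)$ lies in $D^{\leq q+\dim D}$.
\end{enumerate}
\end{cor}

\begin{proof}
We can assume $n=1$ and $E$ integral. The complex in (1) is a filtered colimit of iterated extensions of the complexes in Proposition~\ref{prop:gr}(1). The complex in (2) is the limit of a tower whose successive fibres are as in Proposition~\ref{prop:gr}(2). The transition maps of this tower are surjective on $H^{q+\dim D}$, so no $\varprojlim^1$ appears in the next degree.
\end{proof}

\section{The Swan conductor} \label{sec:swan}

Let $K$ be a henselian discrete valuation field of characteristic $(0,p)$, with arbitrary residue field $k$. We regard $\Spec\OO_K$ with its closed point $Y$ as a vertical log pair, and write $j$ for the divisor $jY$.

\begin{reco} \label{reco:kato}
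Let $q\geq0$. The map from $H^{q+1}(K,\ZZ/p^n(q))$ to $H^{q+1}(K,\QQ_p/\ZZ_p(q))$ is injective, by surjectivity of the Galois symbol, \cite[Thm.~5.12]{BK}. A class $\chi$ in this group has $\sw(\chi)\leq j$ if and only if
\[ \chi_L\cup(1+z)=0\quad\text{in }H^{q+2}(L,\ZZ/p^n(q+1)) \]
for every extension $L/K$ of henselian discrete valuation fields with $\m_L=\m_K\OO_L$ and every $z\in\m_L^{j+1}$, \cite[Prop.~6.3]{Ka}.
\end{reco}

For $j>0$, Proposition~\ref{prop:gr}(2) and Lemma~\ref{lemm:dR} give a map
\[ H^1F^1(-j)\to H^0(\sC_Y,(A/J^1)(-j/p))=\m_K^j/\m_K^{j+1}, \]
which we call the \emph{leading term}.

\begin{lemm} \label{lemm:units}
There is a $c\in\FF_p^\times$ with the following property. If $z\in K$ has valuation $j>0$, the Kummer class of $1+z$ lifts to a class $\kappa(z)\in H^1F^1(-j)$ with leading term $cz$.
\end{lemm}

\begin{proof}
Consider the log pair $X_0=\Spec\ZZ[x,(1+x)^{-1}]$, $D_0=\{x=0\}$. The Kummer class of $1+x$ pulls back to $H^1F^1(0)$. Its restriction to $\sC_{D_0}$ is the Kummer class of $1$, which is zero. By Proposition~\ref{prop:step}(2) it lifts to some $\kappa\in H^1F^1(-D_0)$. Let $\kappa(z)$ be the pullback of $\kappa$ along $x\mapsto z$.

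Let $(X_1,D_1)$ be the reduction of $(X_0,D_0)$ modulo $p$. By Proposition~\ref{prop:gr}(2) and Lemma~\ref{lemm:dR}, the group $H^1(\gr^1_{D_1}(-D_1)/p)$ is $\FF_p\cdot x$. Let $cx$ be the image of $\kappa$. The functor from $\sC_Y$ to the category $\sC$ of $X_0$ factors through $\sC_{D_1}$, so $\kappa(z)$ has leading term $cz$.

Suppose that $c=0$. Then the restriction of $\kappa$ to $X_1$ lifts to $H^1F^1_1(-2D_1)$. On $X_1$ we have maps $\sF^1(E)/p\to N^1(E/p)\to\gr^1_J(E/p)$. As in Lemma~\ref{lemm:dR}, they induce maps
\[ H^1F^1_1(E)\to H^0(X_1,\Omega^1_{X_1}(\log D_1)(E)), \]
natural in the integral divisor $E$. By Recollection~\ref{reco:et}(2) the form $\dlog(1+x)$ would then be a multiple of $x^2\dlog x$. But it equals $\frac{x}{1+x}\dlog x$.
\end{proof}

\begin{prop} \label{prop:swan}
For $q,j\geq0$, the subgroup $H^{q+1}F^q_n(j)$ of $H^{q+1}(K,\ZZ/p^n(q))$ consists of the classes with $\sw(\chi)\leq j$.
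\end{prop}

\begin{proof}
Let $\chi\in H^{q+1}F^q_n(j)$, and let $L$ and $z\neq0$ be as in Recollection~\ref{reco:kato}. The product $\chi_L\cup\kappa(z)$ comes from $H^{q+2}F^{q+1}_n(-1)$, which is zero by Corollary~\ref{cor:range}(2). So $\sw(\chi)\leq j$.

By exhaustiveness, it remains to show that $\sw(\chi)\geq j$ if $j\geq1$ and the image $\xi$ of $\chi$ in $H^{q+1}(\gr^q_Y(j)/p^n)$ is nonzero. Let $\varpi$ be a uniformiser of $K$, let $L$ be the henselisation of $K(\tau)$ for the Gauss valuation, and put $\kappa=\kappa(\tau\varpi^j)$. We will show that $\chi_L\cup\kappa\neq0$.

Over $L$, Corollary~\ref{cor:range} gives for every $n$
\begin{equation} \label{equa:tame}
H^{q+2}(\gr^{q+1}_Y(0)/p^n)\xleftarrow{\sim}H^{q+2}F^{q+1}_n(0)\hookrightarrow H^{q+2}(L,\ZZ/p^n(q+1)).
\end{equation}
So we have to show that $\xi_L\cup\kappa$ is nonzero in the group on the left. We prove this for every nonzero $\xi$ in $H^{q+1}(\gr^q_Y(j)/p^n)$.

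First we reduce to $n=1$. Replacing $\xi$ with a multiple, we can assume $p\xi=0$. The functor $M\mapsto H^{q+1}(\gr_Y^q(j)\otimes M)$ on finite abelian $p$-groups is left exact by Proposition~\ref{prop:gr}(1). So $\xi$ comes from a class with coefficients in $\ZZ/p\subseteq\ZZ/p^n$. By Recollection~\ref{reco:kato}, this inclusion of coefficients induces an injection on the right of Eq.\eqref{equa:tame}, and hence on the left.

Now let $n=1$ and $m=q+1$. By Proposition~\ref{prop:gr}(1), $\xi$ is a class of $\sP_0\cong J^m(j/p)$ with nonzero image $\eta\in\omega^m(j)$. Let $\sZ$ be the complex of Proposition~\ref{prop:gr}(2) with weight $1$ and twist $-j$. The product Eq.\eqref{equa:prod} sends $\sP_0\otimes\sZ$ into the subcomplex
\[ [\ker\varphi_m\to J^m]\simeq\gr^m_J[-1]\quad\text{of}\quad[N^m\xrightarrow{\varphi_m-\iota}A]. \]
The induced map to $\gr^m_J[-1]$ is the projection $\sZ\to(A/J^1)(-j/p)[-1]$ followed by multiplication. Hence $\xi_L\cup\kappa$ is the image of the form $\pm c\,\tau\varpi^j\eta$ under the inclusion of this subcomplex.

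For $K$ we have $T_Y=\Spec k[u^{\pm1}]$, and $\varpi^j\eta$ is a nonzero $m$-form on it. For $L$, the function field of $T_Y$ is $k(u)(\tau)$. Restricted to this field, our class is $\varepsilon(\pm c\,\tau\varpi^j\eta)$ in the notation of Appendix~\ref{app}. It is nonzero by Lemma~\ref{lemm:cartier}.
\end{proof}

\begin{theo} \label{theo:swan}
Let $(X,D)$ be a vertical log pair, $E\geq0$ and $q\geq0$. For a component $Y$ of $D$, let $K_Y$ be the fraction field of the henselisation of $X$ at the generic point of $Y$. A class $\chi\in H^{q+1}\Psi^q_n$ lies in $H^{q+1}F^q_n(E)$ if and only if, for every $Y$, its Swan conductor over $K_Y$ is at most the multiplicity of $E$ along $Y$.
\end{theo}

\begin{proof}
We can assume that $E$ is integral. Necessity follows from Proposition~\ref{prop:swan} by functoriality.

Conversely, choose an integral $E_1\geq E$, minimal such that $\chi\in H^{q+1}F^q_n(E_1)$. Suppose that $Y$ occurs in $E_1-E$. By Proposition~\ref{prop:swan}, the image of $\chi$ in $H^{q+1}(\gr^q_Y(E_1)/p^n)$ vanishes at the generic point of $Y$. Restriction to the generic point is injective on this group. For $n=1$ this follows from Proposition~\ref{prop:gr}(1), since $\omega$ is flat, and the general case follows by left exactness in the coefficients. So $\chi\in H^{q+1}F^q_n(E_1-Y)$, contrary to minimality.
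\end{proof}

\section{Duality} \label{sec:dual}

Let $(X,D)$ be a vertical log pair, with $X$ connected of dimension $d$ and proper over $\ZZ_p$. Then $D$ is connected, and its components are smooth and proper of dimension $d-1$ over $\FF_p$. By Poincar\'e duality and Tate duality, $\Psi^q_n$ has finite cohomology, concentrated in degrees $\leq2d$, and $H^{2d}\Psi^d_n\cong\ZZ/p^n$. By Corollary~\ref{cor:range}(2), $F^d_n(-D)$ lies in $D^{\leq2d-1}$. So the trace factors uniquely through a map
\[ \tr:\Psi^d_n/F^d_n(-D)\to\ZZ/p^n[-2d], \]
which is an isomorphism on $H^{2d}$.

Since $\omega$ has rank $d$, Lemmas~\ref{lemm:N} and~\ref{lemm:dR} show that all twists of $A$ and $N^q$ have finite cohomology on $\sC_Y$, in degrees $\leq2d-1$. Using the conjugate filtration,
\begin{equation} \label{equa:top}
H^{2d-1}(\sC_Y,A(W))=H^{d-1}(Y,\omega^d(W)).
\end{equation}
It follows that each $\gr^q_Y(E)/p^n$ is a perfect complex of $\ZZ/p^n$-modules, in degrees $\leq 2d$. For $E\leq 0$ it also follows that
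\begin{equation} \label{equa:surj}
H^{2d-1}(\sC_Y,A(E/p))\to H^{2d}(\gr^d_Y(E)/p)\quad\text{is surjective.}
\end{equation}

We first show that every component of $D$ sees the trace.

\begin{lemm} \label{lemm:trace}
For every component $Y$ of $D$, the following composite is nonzero:
\[ \lambda:H^{2d-1}(\sC_Y,A((Y-D)/p))\to H^{2d}\bigl(F^d_1(Y-D)/F^d_1(-D)\bigr)\xrightarrow{\tr}\FF_p. \]
\end{lemm}

\begin{proof}
By Eq.\eqref{equa:surj} it is enough to show that $\Psi^d_1/F^d_1(Y-D)$ has no $H^{2d}$. In weight $d$ the complexes of Proposition~\ref{prop:gr}(1) have no cohomology, by Lemma~\ref{lemm:dR}. So $\Psi^d_1=F^d_1(0)$.

Order the components $Y=Y_1,\dots,Y_r$ so that each $Y_i$ with $i\geq2$ meets an earlier one, and put $E_i=Y_1+\dots+Y_i-D$. Then $F^d_1(0)/F^d_1(Y-D)$ is an iterated extension of the $\gr^d_{Y_i}(E_i)/p$ for $i\geq2$. We have $\fl{E_i/p}=E_i$. By Eqs.\eqref{equa:can}, \eqref{equa:top} and \eqref{equa:surj}, the group $H^{2d}$ of this piece is a quotient of
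\[ H^{d-1}(Y_i,\Omega^{d-1}_{Y_i}(B_i)),\qquad B_i=(Y_1+\dots+Y_{i-1})|_{Y_i}. \]
This group is dual to $H^0(Y_i,\OO(-B_i))$, which vanishes since $B_i$ is effective and nonzero.
\end{proof}

\begin{prop} \label{prop:grdual}
Let $E\geq0$ be integral, with positive multiplicity along $Y$. Put $E'=Y-D-E$ and $q'=d-q$. Then the pairing
\[ \gr^q_Y(E)/p^n\otimes_{\ZZ/p^n}\gr^{q'}_Y(E')/p^n\to\gr^d_Y(Y-D)/p^n\xrightarrow{\tr}\ZZ/p^n[-2d] \]
is perfect.
\end{prop}

\begin{proof}
Both factors are perfect complexes, so we can assume $n=1$. Put $W=Y-D$. All cohomology in this proof is over $\sC_Y$. Since $E'\leq0$ has negative multiplicity along $Y$, the pairing comes from a map of complexes
\[ \sP\otimes\sZ\to\sT=\bigl[N^d(W/p)\xrightarrow{\ \sigma^{W/p-W}\varphi_d-\iota\ }A(W/p)\bigr]. \]
Here $\sP$ and $\sZ$ are the complexes of Proposition~\ref{prop:gr} for $(q,E)$ and $(q',E')$.

If $x\in\sP_0$ and $x'\in\sZ_0$, then $xx'$ is killed by both $\varphi_d$ and $\iota$. So $xx'=0$ by Lemma~\ref{lemm:N}. Thus $\sP_0$ and $\sZ_0$ are orthogonal, and it suffices to show that the two induced pairings
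\[ \sP_0\otimes\sZ/\sZ_0\to\sT,\qquad\sP/\sP_0\otimes\sZ_0\to\sT \]
are perfect on cohomology. We reduce both to the following form of Serre duality. By Eq.\eqref{equa:can}, for \emph{any} nonzero $\FF_p$-linear functional on $H^{d-1}(Y,\omega^d(W))$, the wedge product
\begin{equation} \label{equa:serre}
\RG(Y,\omega^a(E))\otimes\RG(Y,\omega^{d-a}(E'))\to\FF_p[1-d]
\end{equation}
is perfect. Any functional will do because this group is one-dimensional over the finite field $H^0(Y,\OO_Y)$.

\emph{The Hodge half.} The first pairing lands in the subcomplex
\[ [\ker\varphi_d\to A(W/p)]\simeq(A/J^{d+1})(W/p)[-1] \]
of $\sT$. Up to shift and sign, it is the case $a=q+1$ of the multiplication
\[ J^a(E/p)\otimes(A/J^{d+1-a})(E'/p)\to(A/J^{d+1})(W/p). \]
Twists of $J^{d+1}$ have no cohomology, so the trace on $H^{2d-1}$ of the target is $\lambda$. The cohomology of $(A/J^d)(W/p)$ lies in degrees $\leq2d-2$, so $\lambda$ remains nonzero on $H^{2d-1}(\gr^d_J(W/p))=H^{d-1}(Y,\omega^d(W))$.

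We prove perfectness for all $a$ by descending induction. For $a\geq d+1$ both factors have no cohomology. The pairings for $a$ and $a+1$ differ by the product
\[ \gr^a_J(E/p)\otimes\gr_J^{d-a}(E'/p)\to\gr^d_J(W/p). \]
By Lemma~\ref{lemm:dR} this is Eq.\eqref{equa:serre}, which is perfect.

\emph{The conjugate half.} The second pairing factors through the complex
\[ [\ker\iota\xrightarrow{\varphi_d}A(W)]\simeq(A/C_{d-1})(W)[-1], \]
which maps to $\sT$ by the inclusion in degree zero and by $\sigma^{W/p-W}$ in degree one. Up to shift and sign, the pairing is the case $b=q'-1$ of the multiplication
\[ (A/C_{d-1-b})(E)\otimes C_b(E')\to(A/C_{d-1})(W). \]
The group $H^{2d-1}$ of the target is $H^{d-1}(Y,\omega^d(W))$. The trace on it pulls back to the functional $\lambda\circ\sigma^{W/p-W}$ on $H^{2d-1}(A(W))$. This is nonzero by Eq.\eqref{equa:top}, because $\fl{W/p}=W$.

We use ascending induction on $b$. For $b<0$ both factors have no cohomology. The pairings for $b-1$ and $b$ differ by the product
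\[ \gr^C_{d-b}(E)\otimes\gr^C_b(E')\to\gr^C_d(W), \]
which is again Eq.\eqref{equa:serre}.
\end{proof}

Let $E\geq0$ be integral. For $E_1\geq E$, Eq.\eqref{equa:prod} pairs $F^q_n(E_1)$ with $F^{d-q}_n(-E-D)$ into $F^d_n(E_1-E-D)$. For $E_1=E$ the target is $F^d_n(-D)$. Taking the colimit over $E_1$, passing to cones, and applying the trace, we get
\[ \theta_E:F^{d-q}_n(-E-D)\to\bigl(\Psi^q_n/F^q_n(E)\bigr)^\vee[-2d]. \]

\begin{theo} \label{theo:duality}
The map $\theta_E$ is an isomorphism. The complexes $F^q_n(E)$ and $F^q_n(-E)$ have finite cohomology groups.
\end{theo}

\begin{proof}
Choose a cofinal sequence $E=E_0<E_1<\cdots$ in which each $E_i-E_{i-1}$ is a component $Y_i$ of $D$. Since Eq.\eqref{equa:prod} is natural in both divisors, the $\theta_{E_i}$ form a map of towers. Both towers have zero derived limit by Theorem~\ref{theo:exh}: the source by completeness, and the target by exhaustiveness.

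The product commutes with restriction to $\sC_{Y_i}$. So by Proposition~\ref{prop:step}(2), the map induced on the cones of the $i$th transition maps is
\[ \gr^{d-q}_{Y_i}(Y_i-D-E_i)/p^n\to\bigl(\gr^q_{Y_i}(E_i)/p^n\bigr)^\vee[-2d]. \]
It is an isomorphism by Proposition~\ref{prop:grdual}. Hence the cones of the $\theta_{E_i}$ form a constant tower with zero limit, and so they vanish.

For finiteness, recall that $\Psi^q_n$ and all graded pieces have finite cohomology. By exhaustiveness, each group $H^iF^q_n(-D)$ is therefore countable. By the duality just proved it is the dual of a discrete torsion group, hence profinite. A countable profinite group is finite. The other complexes differ from $F^q_n(-D)$ by finitely many graded pieces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AV}]
Put $V=X[1/p]$ and $\Lambda=\ZZ/p^n$. The complexes $F^q_n(E)$ and $\Psi^q_n$ are the same for $X$ and for $X_{\ZZ_p}$. Let $\RG_c(V,\Lambda(q))$ be the fibre of $\RG(V,\Lambda(q))\to\Psi^q_n$. Artin--Verdier duality over $\ZZ[1/p]$, \cite[II.3]{Mi}, together with absolute purity, \cite{Fu}, gives an isomorphism of complexes with finite cohomology
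\[ \RG_c(V,\Lambda(d-q))\simeq\RG(V,\Lambda(q))^\vee[-2d-1]. \]
Under it, the boundary map $\Psi^{d-q}_n[-1]\to\RG_c(V,\Lambda(d-q))$ is dual to restriction.

The first group in the corollary is the cohomology of the fibre of $\RG(V,\Lambda(q))\to\Psi^q_n/F^q_n(E)$. Apply $(-)^\vee[-2d-1]$ to this fibre, and use Theorem~\ref{theo:duality} on each connected component of $X_{\ZZ_p}$. We obtain the cone of the composite
\[ F^{d-q}_n(-E-D)[-1]\to\Psi^{d-q}_n[-1]\to\RG_c(V,\Lambda(d-q)). \]
This cone is the fibre product which defines the second group. The last assertion is the case $q=0$, $i=1$, combined with Corollary~\ref{cor:range}(1) and Theorem~\ref{theo:swan}.
\end{proof}

\section{Post-script}

The range of degrees in Theorem~\ref{theo:A}(2) cannot be improved. Above it, the filtration is one by complexes and need not be one by subgroups.

\begin{exam}
Take $X=\Spec\ZZ_p$ with $p$ odd, $q=0$ and $j\geq1$. By Proposition~\ref{prop:gr}(1) and Lemma~\ref{lemm:dR}, the complex $\gr^0_Y(j)/p$ has cohomology $\FF_p$ in each of the degrees $1$ and $2$. The complex $F^0_1(j-1)$ lies in $D^{\leq2}$, so $H^2F^0_1(j)\neq0$. On the other hand, $H^2(\QQ_p,\ZZ/p)=0$.
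\end{exam}

\begin{rema}
We indicate the limits of what has been proved. Theorem~\ref{theo:B} allows arbitrary boundaries, but Theorems~\ref{theo:A} and~\ref{theo:main} require the boundary to be the fibre at $p$. We have not constructed transfers, and we have treated only snc blow-ups, not all abstract admissible blow-ups. This is why Theorem~\ref{theo:B} concerns the category of \cite{KMS} and not that of \cite{KMSY}.
\end{rema}

\appendix

\section{A calculation with the Cartier operator} \label{app}

On qrsp $\FF_p$-algebras let $\sT^m=[N^m\xrightarrow{\varphi_m-\iota}A]$, where $m\geq0$. By Lemma~\ref{lemm:N}, the subcomplex $[\ker\varphi_m\to J^m]$ is quasi-isomorphic to $\gr^m_J[-1]$. For a field $k'$ of characteristic $p$ its inclusion induces a map
\[ \varepsilon:\Omega^m_{k'}\to H^{m+1}(\Spec k',\sT^m). \]
The following is classical in the language of logarithmic forms, cf.\ \cite[\S3]{Ka}.

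\begin{lemm} \label{lemm:cartier}
The kernel of $\varepsilon$ consists of the forms $\zeta-C\zeta$ with $\zeta$ closed, where $C$ is the Cartier operator. If $k'=k(\tau)$ with $\tau$ transcendental and $0\neq\eta\in\Omega^m_k$, then $\varepsilon(\tau\eta)\neq0$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lemm:N} and Recollection~\ref{reco:crys}, the map $(\iota,\varphi_m)$ identifies $N^m$ with the kernel of the surjection $\gamma:J^m\oplus C_m\to\gr^m_J$, $\gamma(x,y)=\bar x-C\bar y$. So $\sT^m$ is quasi-isomorphic to
\[ [J^m\oplus C_m\to A\oplus\gr^m_J],\qquad(x,y)\mapsto(y-x,\gamma(x,y)). \]
For $x\in J^m$ the differential identifies $(x,0)$ with $(0,\bar x)$. Hence $\varepsilon$ is induced by the inclusion of the summand $\gr_J^m$ in degree one. Its kernel is the image under $\gamma$ of $H^m$ of the quotient complex $[J^m\oplus C_m\to A]$. Over $k'$ the cohomology of this quotient is the fibre of the surjection $\Omega^{\geq m}\oplus\tau^{\leq m}\Omega^\bullet\to\Omega^\bullet$, which is the group of closed $m$-forms in degree $m$. This proves the first claim.

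Suppose that $\tau\eta=\zeta-C\zeta$ with $\zeta$ closed. We can assume that $k$ is finitely generated. Expand $\zeta$ over $k((\tau^{-1}))$ as $\sum_{i\leq e}\tau^i\zeta_i$, with $\zeta_i\in\Omega^m_k\oplus\Omega^{m-1}_k\dlog\tau$ and $\zeta_e\neq0$. Each term $\tau^i\zeta_i$ is closed. The operator $C$ sends it to a term of degree $i/p$, and to zero if $p\nmid i$. Comparing the terms of highest degree gives $e=1$ and $\zeta_1=\eta$. So $\tau\eta$ is closed. But $d(\tau\eta)=d\tau\wedge\eta+\tau\,d\eta$ is nonzero.
\end{proof}

\end{document}
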